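# The geometry of constant mean curvature hypersurfaces with finite asymptotic boundary

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We determine the shape of a properly embedded hypersurface of constant mean curvature $H\ge1$ in $\mathbb H^{n+1}$, $n\ge2$, near an isolated point of its asymptotic boundary. Exactly one end goes to such a point. For $H=1$ it is asymptotic to a horosphere or, if $n=2$, possibly to a catenoid cousin end. For $H>1$ it converges exponentially to a Delaunay hypersurface. Nothing is assumed about topology, curvature or area. In particular, a finite asymptotic boundary forces finite topology.

M. do Carmo and B. Lawson proved that an asymptotic boundary consisting of one point characterizes horospheres [3]. G. Levitt and H. Rosenberg proved that two points force rotational symmetry [10]. These arguments reflect the whole hypersurface, and they do not describe an individual end. For $H<1$, M. do Carmo, J. Gomes and G. Thorbergsson showed that there are no isolated points at all [2].

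Individual ends are understood when they are annuli in $\mathbb H^3$. For $H>1$ they are asymptotically Delaunay by the work of N. Korevaar, R. Kusner, W. Meeks and B. Solomon [8], which followed the Euclidean theory [11], [9]. For $H=1$, P. Collin, L. Hauswirth and H. Rosenberg proved that they are regular and have finite total curvature [4], and their asymptotics then come from [13]. Consequently the horosphere is the only properly embedded plane in $\mathbb H^3$ with constant $H\ge1$.

The proofs depend on the way curves separate an annulus. This leaves two questions which, as far as we know, have remained open. Does the classification of ends persist in higher dimensions, or in infinite genus, once the end is known to have a single limit point? And does simple topology still force a single limit point when $n\ge3$?

*Definition.* An *isolated end* is a connected, noncompact, properly embedded hypersurface $E\subset\mathbb H^{n+1}-\operatorname{int}B$ of constant mean curvature $H\ge1$, whose asymptotic boundary $\partial_\infty E$ is one point. Here $B$ is a closed ball, $E$ is transverse to $\partial B$, and $\partial E=E\cap\partial B$.

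The first question has a positive answer (Theorems 1, 2 and 3). This is a counterpart of the theorem of L. Caffarelli, B. Gidas and J. Spruck on isolated singularities of the Yamabe equation [1].

The second has a negative answer for every $n\ge3$ and every $H\ge1$: there is a properly embedded example diffeomorphic to $\mathbb R^n$ whose asymptotic boundary is an arc (Theorem 5). The construction follows the equivariant method of W.-Y. Hsiang [7]. The characterization of horospheres by stability was also recently shown to fail for $n\ge3$, through examples with two ends [14] and with infinitely many ends [5].

Our starting point is an idea in the proof of Theorem 4 of [4]. There, Alexandrov reflection is carried out until the reflected surface hits a ball containing $\partial E$, and a large flat disk is then reflected into the mean convex side. In [4] the gradient estimate which supplies this disk comes from the trace of the annulus on its tangent horospheres. We show that reflection supplies the disk by itself, at a suitably chosen low point. The image of the disk then carries the estimate to the other points. We also use the flux of [9], [8], and our last step for $H>1$ is modelled on [1].

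Section 2 locates the mean convex side, and Section 3 proves the gradient estimate. Sections 4 and 5 treat $H=1$ and $H>1$. Section 6 contains the global results.

## 2. The mean convex side of an isolated end

We use the upper half-space $\{X=(x,h):x\in\mathbb R^n,\ h>0\}$. Norms and inner products are Euclidean unless stated otherwise, and $r=|x|$. We normalize an isolated end so that
$$\partial_\infty E=\{\infty\},\qquad B\subset\{|X|\le1\}.$$

The complement of $B$ is simply connected, so $E$ divides it into two open components. Let $W$ be the one into which the mean curvature vector points, $V$ the other one, and $K$ the closure of $W$ in $\mathbb H^{n+1}$. Let $N$ be the Euclidean unit normal pointing into $W$. Recall that $E-\partial E$ is real analytic.

Call a closed horoball *finite* if its base point is in $\mathbb R^n$. Any point outside a closed ball lies in a finite horoball disjoint from that ball.

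**Lemma 1.** *Suppose a finite horoball, disjoint from $B$, touches $E$ at $Y$, and its interior misses $E$ near $Y$. Then $N(Y)$ points out of the horoball. Moreover, $K\cap\{|X|\le R\}$ is compact in $\mathbb H^{n+1}$ for every $R$.*

*Proof.* If $N(Y)$ pointed inward, the maximum principle would make $E$ coincide with the horosphere near $Y$. By analyticity $E$ would contain the horosphere, contrary to $\partial_\infty E=\{\infty\}$.

Each point of $\mathbb R^n$ is the center of a small half-ball contained in $W$ or in $V$. By connectedness it is the same component for all points. Take a finite horoball which meets $E$ and misses $B$, and shrink it until its last contact with $E$. By the first assertion its interior then lies in $V$. So all the small half-balls lie in $V$, which gives the compactness. ∎

Let $\delta$ be the hyperbolic distance to the axis $\{x=0\}$, so that $\sinh\delta=r/h$. With $t=\ln|X|$ and $\omega=x/r$, the metric is
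$$d\delta^2+\cosh^2\delta\,dt^2+\sinh^2\delta\,d\omega^2.$$
The tube of radius $\delta$ has mean curvature
$$\mathcal H(\delta)=\tfrac1n\big((n-1)\coth\delta+\tanh\delta\big).$$
This function has negative derivative and decreases from $+\infty$ to $1$. The rotational graph $\delta=\rho(t)$ has mean curvature, toward the axis,
$$\frac{\mathcal H(\rho)}{\lambda}-\frac{\rho''-\rho'^2\tanh\rho}{n\lambda^3\cosh^2\rho},\qquad \lambda=\Big(1+\frac{\rho'^2}{\cosh^2\rho}\Big)^{1/2}.\tag{1}$$

**Lemma 2.** *Let $S\subset\{|t-T|\le\tau,\ \delta\le\eta\}$ be compact. Suppose that $S$ meets $\{t=T\}$ and that, in $\{|t-T|<\tau\}$, it is a hypersurface without boundary of constant mean curvature $H\ge0$. Then*
$$H\ge\mathcal H(\eta)\,(1+4\eta^2/\tau^2)^{-1/2}-\eta/\tau^2.$$

*Proof.* Put $\varphi=\delta-\eta(t-T)^2/\tau^2$. This function is positive somewhere on $S$. Indeed, if the given point of $S\cap\{t=T\}$ is on the axis, we can move along $S$ in a direction orthogonal to the axis.

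So $\varphi|_S$ has its maximum at a point with $\delta>0$ and $|t-T|<\tau$. There $S$ touches from inside a rotational graph with $\rho\le\eta$, $|\rho'|\le2\eta/\tau$ and $\rho''=2\eta/\tau^2$. Now apply (1). ∎

## 3. Alexandrov reflection and the lowest sheet

For $c\in\mathbb R^n$, let $D(c,s)$ be the open Euclidean half-ball of center $c$ and radius $s$. Let $\iota_s$ be the inversion in its boundary hemisphere, which is a hyperbolic reflection. If $s<|c|-1$, then
$$\iota_s(B)\subset D(c,s)\cap\{h\le s^2/(|c|-1)^2\}.\tag{2}$$
We say $(c,\ell)$ is *admissible* if $0<\ell<|c|-1$ and $\iota_s(B)\cap K=\emptyset$ for $0<s\le\ell$.

**Lemma 3.** *If $(c,\ell)$ is admissible, then $\iota_s(K\cap D(c,s))\subset K$ for $s\le\ell$, and $\langle N,X-c\rangle\ge0$ on $E\cap D(c,\ell)$.*

*Proof.* The sets $K_s=K\cap\overline{D(c,s)}$ are compact, and they are empty for small $s$. By admissibility, $K_s\cup\iota_s(K_s)$ misses $B$. So Alexandrov's procedure applies as $s$ increases to $\ell$. It gives both conclusions unless, for some $s$, the interior or boundary maximum principle makes $E$ and $\iota_s(E)$ agree on an open set.

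In that case let $Z$ be the set of points $X$ such that $X$ and $\iota_s(X)$ lie in $E-\partial E$ and the germs of $E$ and $\iota_s(E)$ at $X$ agree. This set is nonempty, open in $E$ and invariant under $\iota_s$. It therefore lies in the compact set $K_s\cup\iota_s(K_s)$, which misses $\partial E$. By analyticity $Z$ is closed. Hence $E=Z$ is compact, a contradiction. ∎

Define
$$u(x)=\inf\{h:(x,h)\in K\}\in(0,+\infty].$$
By Lemma 1, $u$ is lower semicontinuous, and the infimum is attained on $E$ when it is finite and $|x|>1$.

**Lemma 4.** *Let $|y|\ge4$ and $0<L\le|y|/4$. Assume that $u(y)\le L/20$, and that $u>4L^2/|y|^2$ on $\{|x-y|<2L\}$. Put*
$$Q=\{|x-y|\le L/2,\ h\le L/2\}.$$
*Then $E\cap Q$ is the graph of $u$ over the whole base of $Q$, and $K\cap Q=Q\cap\{h\ge u\}$. On this base $u$ is smooth, $|\nabla\ln u|\le2/L$ and $u\le8u(y)$.*

*Proof.* If $|c-y|\le L$, then $|c|-1\ge|y|/2$, and (2) shows that $(c,L)$ is admissible.

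Let $X=(x,h)\in E\cap Q$ and write $N=(N',N_{n+1})$. Apply Lemma 3 with $c=x+Le/2$, for each unit vector $e\in\mathbb R^n$. We obtain
$$|N'|\le(2h/L)\,N_{n+1}.$$
So $N_{n+1}>0$, and a rising vertical segment in $Q$ can cross $E$ only from $V$ to $W$. It therefore crosses at most once. Thus $E\cap Q$ is part of the graph of $u$, with $|\nabla\ln u|\le2/L$.

Continue this graph from $y$ along the radii of the base. Its height stays between $u(y)/8$ and $8u(y)<L/2$, so it covers the base. ∎

**Proposition 1.** *Let $r=|x|\ge r_0=2^{14}$ and $u(x)\le r/r_0$. Then Lemma 4 applies at $x$ with some $L\ge2^{-9}r\min(\sqrt{u(x)},1)$. In particular, $u$ is smooth near $x$ and*
$$|\nabla u|\le2^{10}\max(\sqrt u,u)/r\quad\text{at }x.\tag{3}$$

*Proof.* Put $f=\min(\sqrt u,1)$. Suppose that $|y|\ge3r/4$, $0<m\le1$, and
$$f(z)\ge m-4|z-y|/r\quad\text{for all }z\in\mathbb R^n.\tag{4}$$
Take $L=rm/16$. For $|z-y|<2L$ we have $u(z)\ge m^2/4>4L^2/|y|^2$. So Lemma 4 applies at $y$ as soon as $u(y)\le L/20$.

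Let $y$ minimize $z\mapsto f(z)+4|z-x|/r$, and let $m_0\le f(x)\le1$ be the minimum value. Then $s=|x-y|\le r/4$. Condition (4) holds for the pair $(y,f(y))$ and for the pair $(x,m_0)$. We claim that
$$f(x)\le32\,m_0.\tag{5}$$

This is clear if $f(y)=1$. Otherwise $u(y)=f(y)^2$, and Lemma 4 applies at $y$ with $L=rf(y)/16$. If $s\le L/2$, it gives $u(x)\le8f(y)^2$, and (5) follows.

If $s>L/2$, consider the point $X=(x,k)$, where $k=(128s/r)^2\le s$. Its inverse in the hemisphere of center $y$ and radius $L/2$ lies in $D(y,L/2)\subset Q$, at height
$$\frac{L^2k}{4(s^2+k^2)}\ge\frac{L^2k}{8s^2}=8u(y).$$
This inverse belongs to $K$ by Lemma 4. As $(y,L)$ is admissible, Lemma 3 gives $X\in K$. Hence $f(x)\le128s/r\le32m_0$, and (5) is proved.

Finally, use the pair $(x,m_0)$, for which $L=rm_0/16\ge2^{-9}rf(x)$. We have $u(x)/f(x)=\max(\sqrt{u(x)},u(x))\le r/r_0$. So $u(x)\le L/20$, and Lemma 4 applies. ∎

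## 4. The regularity of isolated ends of mean curvature one

**Theorem 1.** *Let $E$ be an isolated end with $H=1$. Outside a compact set, $E$ is the graph of $u$ over an exterior domain $\{r\ge R\}$, with $N$ pointing up. Moreover $u/r\to0$ and $\nabla u\to0$.*

*Proof.* Being connected and unbounded, $E$ meets $\{t=T\}$ for all large $T$. If $\delta\le\eta$ on $E$, Lemma 2 with $\tau\to\infty$ would give $1\ge\mathcal H(\eta)$, which is false. Hence the function
$$\mu(r)=\min_{|x|=r}u(x)/r$$
has $\liminf_{r\to\infty}\mu(r)=0$.

Since $\mathcal H>1$, the function $\delta$ has no local maximum on $K\cap\{r>1\}$. Therefore $\mu(r_2)\ge\min(\mu(r_1),\mu(r_3))$ whenever $1<r_1<r_2<r_3$. It follows that $\mu$ is nonincreasing beyond any radius $r>2$ with $\mu(r)<\mu(2)$. So $\mu$ eventually decreases to $0$.

Fix a large $r$, and integrate (3) along great circles of $\{|x|=r\}$, starting at a minimum of $u$. As long as $u\le r/r_0$, we get $u\le C\max(r\mu(r),1)$ with an absolute constant $C$. For large $r$ this bound is less than $r/r_0$. By Proposition 1 and lower semicontinuity, it extends to the whole sphere. Thus $E$ contains the graph $\Gamma$ of $u$ over some $\{r\ge R\}$, with $u/r\to0$. By (3), $\nabla u\to0$.

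Suppose $E-\Gamma$ is unbounded. Extend $\Gamma$ to the graph $\widetilde\Gamma$ of a positive continuous function on $\mathbb R^n$. The part of $E$ below $\widetilde\Gamma$ lies over $\{r\le R\}$. So there is a closed ball $B'$ containing this part, as well as $B$ and $\widetilde\Gamma-\Gamma$.

Take a finite horoball which meets $E-\Gamma$ and misses $B'$. Shrink it until its last contact with $E-\Gamma$, at a point $Y$. By Lemma 1, the geodesic from $Y$ to the base point starts in $V$. It starts above $\widetilde\Gamma$ and ends below it, and after $Y$ it can meet $E\cup B'$ only on $\Gamma$. It therefore reaches $\Gamma$ from above while still in $V$. But the points just above $\Gamma$ are in $W$, a contradiction. ∎

**Theorem 2.** *Let $E$ be an isolated end with $H=1$. If $n=2$, then $E$ is regular, has finite total curvature, and is asymptotic to a horosphere end or a catenoid cousin end. If $n\ge3$, there are constants $u_\infty>0$ and $m\in\mathbb R$ such that*
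$$u=u_\infty-m\,r^{2-n}+O(r^{1-n}),\qquad r|\nabla u|+r^2|\nabla^2u|=O(r^{2-n}).$$

*Proof.* Theorem 10 of [4] gives the conclusion for every properly embedded annular end with $H=1$ in $\mathbb H^3$. By Theorem 1 this settles $n=2$.

Let $n\ge3$ and $q=(1+|\nabla u|^2)^{1/2}$. The equation $H=1$ reads
$$a^{ij}u_{ij}=n(q-1)/u,\qquad a=I-q^{-2}\,\nabla u\otimes\nabla u.$$
Put $k=(n-2)/2$ and $w=u^{-k}$. Differentiation gives
$$\mathcal Lw:=a^{ij}w_{ij}-\langle b,\nabla w\rangle=0,\qquad b=\frac{n(2q+1)}{2q^2(q+1)^2}\,\frac{|\nabla u|^2\,\nabla u}{u}.$$
By (3) and Theorem 1, $|a-I|+r|b|\to0$.

For $r_j\to\infty$, consider $w_j(x)=w(r_jx)/w(r_je_1)$. By the Harnack inequality and the $W^{2,p}$ estimates [6, Chapter 9], a subsequence converges in $C^{1,1/2}_{\rm loc}(\mathbb R^n-\{0\})$ to a positive harmonic function. By the theorems of Bôcher and Liouville, the limit is $\alpha_0+\beta_0r^{2-n}$ with $\alpha_0,\beta_0\ge0$.

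The function $r^k\max_{|x|=r}w=\mu(r)^{-k}$ is eventually nondecreasing. So $\alpha_0r^k+\beta_0r^{-k}$ is nondecreasing on $(0,\infty)$, and $\beta_0=0$. Every limit is thus constant, and $r|\nabla w|/w\to0$. Consequently $w=r^{o(1)}$, $|\nabla u|\le r^{-1+o(1)}$, and
$$|a-I|+r|b|=O(r^{-3/2}).\tag{6}$$

The convergence of the $w_j$ also bounds the rescaled coefficients of $\mathcal L$ in $C^{1/2}$. Suppose $w-\alpha=O(r^\gamma)$ for a constant $\alpha$. The Schauder estimates then give $r|\nabla w|+r^2|\nabla^2w|=O(r^\gamma)$, and (6) gives $\Delta w=O(r^{\gamma-7/2})$.

We use the following standard fact [12]. If $\sigma\notin\mathbb Z$, a function on an exterior domain whose Laplacian is $O(r^{\sigma-2})$ differs from a harmonic function by $O(r^\sigma)$. In our situation the harmonic function is $O(r^{1/4})$, so it has the form $\alpha+\beta r^{2-n}+O(r^{1-n})$.

Start with $\alpha=0$ and $\gamma=1/4$. Each application replaces $\gamma$ by $\max(\gamma-3/2,\,2-n)$. We reach $\gamma=2-n$ in finitely many steps, and one more gives
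$$w=\alpha+\beta r^{2-n}+O(r^{1-n}).\tag{7}$$
Since $w=r^{o(1)}$, we have $\alpha>0$. The assertions about $u=w^{-1/k}$ follow. ∎

## 5. Isolated ends of mean curvature greater than one

In this section $H>1$. Let $e_t,e_\delta$ be the Euclidean unit vectors along $\partial_t,\partial_\delta$, and decompose $N=N_te_t+N_\delta e_\delta+N^\perp$ orthogonally.

**Lemma 5.** *The function $\delta$ is bounded on $K$. There is $R_0$ such that, on $E\cap\{r\ge4R_0\}$,*
$$|N^\perp|\le2R_0/r,\qquad |N_t|\le-2N_\delta/\sinh\delta.$$

*Proof.* If $\delta$ is unbounded, there are $x_j\to\infty$ with $u(x_j)/|x_j|\to0$. In Proposition 1 we then have $L/u(x_j)\to\infty$. So some $K\cap Q$ contains a hyperbolic ball whose radius $R$ satisfies $\coth R<H$. Lower this ball inside $Q$, by homotheties centered at $(x_j,0)$, until it touches $E$. At the contact point $H\le\coth R$, a contradiction.

We can therefore choose $R_0>1$ with $K\cap\{h\le1\}\subset\{|X|\le R_0\}$. By (2), $(c,|c|-R_0)$ is admissible whenever $|c|>R_0$. Thus, for $X\in E$,
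$$\langle N,X-c\rangle\ge0\quad\text{if }|X-c|<|c|-R_0.\tag{8}$$

Letting $c\to\infty$ in a unit direction $e$, we find $\langle N,e\rangle\le0$ whenever $\langle x,e\rangle>R_0$. This implies $|N^\perp|\le R_0(r^2-R_0^2)^{-1/2}$, and hence the first inequality.

Next take $c=\kappa|X|^2\omega/r$. When $r\ge4R_0$, the condition in (8) holds for all $\kappa\ge2/3$, and
$$X-c=|X|\big((1-\kappa)e_t-\kappa\,e_\delta/\sinh\delta\big).$$
The values $\kappa=2/3$ and $\kappa=2$ give the second inequality. ∎

Let $\rho(t,\omega)$ be the largest value of $\delta$ on the intersection of $K$ with the ray on which $(t,\omega)$ is fixed. Put $\rho=0$ if this intersection is empty.

Fix $\eta>0$. For large $t$, Lemma 5 bounds $-N_\delta$ away from zero on $E\cap\{\delta\ge\eta\}$. In that region each ray crosses $E$ only from $W$ to $V$, so
$$K\cap\{\delta>\eta\}=\{\eta<\delta\le\rho\}.$$
Moreover $\max(\rho,\eta)$ is uniformly Lipschitz, and
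$$|\nabla_\omega\rho|\le C(\eta)e^{-t}\quad\text{where }\rho>\eta.\tag{9}$$

Following [9], [8], define the flux of the Killing field $\partial_t$ by
$$F=\frac1{|S^{n-1}|}\Big(\int_{E\cap\{t=T\}}\langle\nu,\partial_t\rangle-nH\int_{K\cap\{t=T\}}|\partial_t|\Big).$$
All quantities in this formula are hyperbolic, and $\nu$ is the conormal pointing toward increasing $t$. By the divergence theorem, $F$ does not depend on the regular value $T>0$. It may also be computed with any homologous cycle of $E$ and a chain spanning that cycle. On a rotational graph it equals
$$\mathcal F(\rho,\rho')=\lambda^{-1}\sinh^{n-1}\rho\,\cosh\rho-H\sinh^n\rho.$$
This is a first integral of the *profile equation*, obtained by setting (1) equal to $H$.

**Lemma 6.** *Any sequence $t_j\to\infty$ has a subsequence along which $\rho(t+t_j,\omega)$ converges locally uniformly to a function $\rho_\infty(t)\not\equiv0$. Over each compact interval where $\rho_\infty>0$, the following hold:*

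a) *the convergence is smooth;*

b) *for large $j$, the translate of $K$ by $-t_j$ is exactly $\{\delta\le\rho(t+t_j,\omega)\}$;*

c) *$\rho_\infty$ solves the profile equation with $\mathcal F=F$.*

*Proof.* The Lipschitz bounds, (9) and a diagonal argument in $\eta$ give the limit. If it vanished identically, Lemma 2 with $\eta\to0$ would give $H=\infty$.

Where $\rho_\infty>0$, the functions solve a quasilinear elliptic equation and have bounded gradient. Interior estimates give a). Over a slightly larger interval, the rest of the translate of $E$ lies in $\{\delta\le\eta\}$ for large $j$, with $\eta$ as small as we wish. By Lemma 2 it has no points over the given interval. This proves b), and c) follows. ∎

The next lemma excludes degeneration to a chain of spheres. Its proof needs no information about the necks between the spheres.

**Lemma 7.** *The flux $F$ is positive.*

*Proof.* Suppose $F\le0$. Take a limit $\rho_\infty$ and a component $J$ of $\{\rho_\infty>0\}$.

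If $\inf_J\rho_\infty>0$, then $J=\mathbb R$. A limit of translates of $\rho_\infty$ then solves the profile equation with $\mathcal F=F$ and attains its minimum. At the minimum, (1) gives $H\le\mathcal H(\rho)<\coth\rho$. This means $\mathcal F>0$, a contradiction.

So $\inf_J\rho_\infty=0$, and therefore $F=0$. The spheres centered on the axis with radius $R$, $\coth R=H$, realize all initial data with $\rho>0$ and $\mathcal F=0$. Hence $\rho_\infty|_J$ describes such a sphere $S$.

Let $E_j,W_j$ be the translates of $E,W$. By Lemma 6, bands in $E_j$ converge smoothly to $S$ away from its poles. Also, each compact subset of the open ball bounded by $S$ lies in $W_j$ for large $j$.

Near the upper pole we use graphs $t=v(\delta,\omega)$ over the disk $U=\{\delta\le R/2\}$ of the hyperplane $\{t=0\}$. Such a graph has mean curvature $H$, toward decreasing $t$, when
$$\operatorname{div}\Phi(v)=-nH\cosh\delta,\qquad \Phi(v)=\frac{\cosh^2\delta\ \nabla v}{(1+\cosh^2\delta\,|\nabla v|^2)^{1/2}}.\tag{10}$$
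Here we use the hyperbolic metric of $U$.

Let $v_0$ be the solution describing the cap of $S$. Near $\partial U$, the band of $E_j$ is the graph of a function $v_j$ converging smoothly to $v_0$. The linearization of (10) has no term of order zero, so its Dirichlet problem is uniquely solvable. The implicit function theorem gives solutions $\tilde v_j$ on all of $U$, equal to $v_j$ on $\partial U$ and converging to $v_0$ in $C^2$.

Fix a small $s_0>0$ and take $j$ large. The graph of $\tilde v_j-s_0$ lies in $W_j$. So does the boundary of the graph of $\tilde v_j-s$, for $0<s\le s_0$. Now decrease $s$. At a first contact with $E_j$ for some $s>0$, the two mean curvature vectors would agree, since $W_j$ lies just below the graph. The maximum principle would put the whole graph, including its boundary, in $E_j$. Hence there is no contact before $s=0$, and $v_j\ge\tilde v_j$ in $U$ near $\partial U$.

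By the maximum principle and Hopf's lemma, either $E_j$ contains the graph of $\tilde v_j$, or $\partial_\delta v_j<\partial_\delta\tilde v_j$ everywhere on $\partial U$. In the second case, compute the flux along the cycle over $\partial U$. Using (10), we get
$$|S^{n-1}|\,F=\int_{\partial U}\langle\Phi(\tilde v_j)-\Phi(v_j),\partial_\delta\rangle>0,$$
because the tangential derivatives agree and $\langle\Phi(v),\partial_\delta\rangle$ is strictly increasing in $\partial_\delta v$. This contradicts $F=0$.

So a disk in $E_j$ closes the band at the upper pole. The same argument applies at the lower pole. Then $E$ contains a closed hypersurface, although it is connected and noncompact. ∎

We recall the solutions with $\mathcal F>0$. We have
$$\frac{d}{d\rho}\mathcal F(\rho,0)=n\sinh^{n-1}\rho\,\cosh\rho\,(\mathcal H(\rho)-H).$$
Also, $\mathcal F$ decreases to a negative limit as $|\rho'|$ increases. So $\mathcal F$ has exactly one critical point, a nondegenerate maximum, and its other nonempty positive level sets are closed curves. The corresponding solutions are constant or periodic. Their graphs are the *Delaunay hypersurfaces*.

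**Theorem 3.** *Let $E$ be an isolated end with $H>1$. Outside a compact set, $E$ is a graph $\delta=\rho(t,\omega)$ over $[T,\infty)\times S^{n-1}$, with $W$ on the side of the axis. There is a Delaunay solution $\rho_D$ such that $\rho-\rho_D$ and its derivatives of order at most two are $O(e^{-t/4})$.*

*Proof.* Since $F>0$, the equation $\mathcal F=F$ bounds $\rho$ below by a positive constant. So every limit in Lemma 6 satisfies this lower bound on all of $\mathbb R$. Hence $E$ is eventually a graph on which $\rho$ is bounded away from zero and has bounded derivatives of every order.

By (9) and interpolation, $\nabla_\omega\rho$ and its derivatives are $O(e^{-t/2})$. Fix $\omega_0$ and put $\bar\rho(t)=\rho(t,\omega_0)$. Then $\bar\rho$ solves the profile equation up to an error $O(e^{-t/2})$, and
$$\mathcal F(\bar\rho,\bar\rho')=F+O(e^{-t/2}).$$

If $F$ is the maximum of $\mathcal F$, then $(\bar\rho,\bar\rho')$ is within $O(e^{-t/4})$ of the equilibrium.

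Otherwise, choose coordinates $(\mathcal F,\theta)$ near the closed orbit, with $\theta\in\mathbb R/\mathbb Z$, in which the profile equation becomes $\mathcal F'=0$, $\theta'=1/P(\mathcal F)$. Here $P$ is the period, a smooth function. Along $\bar\rho$ we have $\theta'=1/P(F)+O(e^{-t/2})$. So $\theta-t/P(F)$ converges at this rate, and its limit determines $\rho_D$.

In both cases the equation gives the estimate for $\bar\rho''$. ∎

## 6. Finite asymptotic boundary and finite topology

**Theorem 4.** *Let $M\subset\mathbb H^{n+1}$ be a connected, properly embedded hypersurface without boundary, of constant mean curvature $H\ge1$.*

a) *Each isolated point of $\partial_\infty M$ is the limit of exactly one end, described by Theorems 1, 2 and 3.*

b) *If $H=1$, $n\ge3$ and $M$ is not a horosphere, the coefficient $m$ of this end is positive.*

c) *If $\partial_\infty M$ has $k$ points, then $M$ is diffeomorphic to a closed manifold with $k$ punctures.*

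*Proof.* Put the isolated point at $\infty$. Choose a hyperplane $\Pi$ whose asymptotic boundary misses $\partial_\infty M$ and separates $\infty$ from the other points of $\partial_\infty M$. Then $M\cap\Pi$ is compact. Let $B$ be a large ball which contains this set, meets $M$, and has boundary transverse to $M$. There are finitely many components of $M-\operatorname{int}B$, and those accumulating at $\infty$ are isolated ends.

If $H=1$, a distant vertical line crosses each of these ends once and meets no other part of $M$. If $H>1$, the same holds for a distant ray on which $(t,\omega)$ is fixed. At all crossings the mean curvature vector points to the same side along the line or ray. But $M$ bounds its mean convex side, so these sides must alternate. This proves a) and c).

For b), suppose $h\ge u_\infty$ somewhere on $M$. Then $h$ attains its maximum on $M$. The region above this level is on the mean convex side, so the maximum principle makes $M$ a horosphere.

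Thus $u<u_\infty$, that is, $w>\alpha$ in (7). By (6), the function $\psi=r^{2-n}+r^{1-n}$ satisfies $\mathcal L\psi>0$ for large $r$. The maximum principle gives $w-\alpha\ge\varepsilon\psi$ for some $\varepsilon>0$. Hence $\beta>0$ and $m>0$. ∎

A properly embedded annular end in $\mathbb H^3$ with constant $H\ge1$ has a single limit point [4], [8]. Together with Theorem 4 this gives:

**Corollary 1.** *A connected, properly embedded surface in $\mathbb H^3$ of constant mean curvature $H\ge1$ has finite topology if and only if its asymptotic boundary is finite.*

In higher dimensions only the implication of Theorem 4 survives.

**Theorem 5.** *For every $n\ge3$ and $H\ge1$, there is a properly embedded hypersurface of constant mean curvature $H$ in $\mathbb H^{n+1}$ which is diffeomorphic to $\mathbb R^n$ and whose asymptotic boundary is a closed half-circle.*

*Proof.* Let $\Sigma$ be a totally geodesic $2$-plane, with Fermi coordinates $(s,t)$ about a geodesic $\{s=0\}$. From now on $\delta$ denotes the distance to $\Sigma$. The metric is
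$$d\delta^2+\cosh^2\delta\,(ds^2+\cosh^2s\,dt^2)+\sinh^2\delta\,d\omega^2,\qquad\omega\in S^{n-2}.$$

In the appendix we construct a continuous function $\rho$ on $[0,\infty)$, vanishing only at $0$, such that $M=\{s\ge0,\ \delta=\rho(s)\}$ is smooth and has mean curvature $H$.

This hypersurface is properly embedded. Its slice $\{t=0\}$ is obtained by rotating a half-line which meets the axis of rotation only at its endpoint, and orthogonally. So the slice is diffeomorphic to $\mathbb R^{n-1}$, and $M$ is diffeomorphic to $\mathbb R^n$.

A divergent sequence in $M$ has divergent orthogonal projection on $\Sigma$, and the two sequences have the same limit points at infinity. Hence $\partial_\infty M$ is the asymptotic boundary of the half-plane $\{s\ge0\}$ of $\Sigma$. ∎

## Appendix: The profile curve of Theorem 5

Put $k=n-2\ge1$. Near $\delta=0$, write the curve as $s=\sigma(\delta)$, and let $q=(1+\cosh^2\delta\,\sigma'^2)^{1/2}$. The mean curvature toward increasing $s$ is $H$ when
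$$\big(q^{-1}\sinh^k\delta\,\cosh^3\delta\,\cosh\sigma\ \sigma'\big)'=\sinh^k\delta\,\cosh\delta\,\big(q\sinh\sigma+nH\cosh\delta\cosh\sigma\big).$$

Integrate from $0$, with $\sigma(0)=0$. On a short interval, the resulting equation for $q^{-1}\cosh\delta\,\sigma'$ is a fixed point problem for a contraction in the uniform norm. Its solution satisfies
$$\sigma'=\frac{nH}{n-1}\,\delta+o(\delta).$$
The corresponding hypersurface is a $C^1$ weak solution across $\delta=0$, so it is smooth. Inverting $\sigma$ defines $\rho(s)$ for small $s\ge0$.

For $s>0$, the function $\rho$ solves the Euler–Lagrange equation of
$$\cosh s\,\Big(\sinh^k\rho\,\cosh\rho\,\sqrt{\cosh^2\rho+\rho'^2}-H\,G(\rho)\Big),\qquad G(\rho)=n\int_0^\rho\sinh^k\delta\,\cosh^2\delta\,d\delta.$$
Consequently the quantity
$$\mathcal E=\frac{\sinh^k\rho\,\cosh^3\rho}{\sqrt{\cosh^2\rho+\rho'^2}}-H\,G(\rho)$$
satisfies
$$\mathcal E'=\tanh s\ \frac{\sinh^k\rho\,\cosh\rho\ \rho'^2}{\sqrt{\cosh^2\rho+\rho'^2}}\ge0.$$

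We have $\mathcal E\to0$ as $s\to0$, and $\mathcal E'>0$ for small $s>0$. Fix a small $s_1>0$. For $s\ge s_1$, and as long as the solution exists,
$$\sinh^k\rho\,\cosh^2\rho\ge\mathcal E\ge\mathcal E(s_1)>0.$$
Since $k\ge1$, this keeps $\rho$ away from zero. This is the step that fails for $n=2$.

Comparing derivatives shows that $G(\rho)\ge\sinh^{k+1}\rho\,\cosh\rho$. As $\mathcal E>0$ and $H\ge1$, it follows that
$$\sqrt{\cosh^2\rho+\rho'^2}\le\cosh^2\rho/\sinh\rho,$$
that is, $|\rho'|\le\coth\rho$. So $\rho'$ is bounded for $s\ge s_1$, and the solution exists and is positive for all $s>0$.
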